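\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Lmod}[1]{\mathrm{L}_{\mathrm{mod},#1}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\Bcr}{B_{\mathrm{crys}}^+}
\newcommand{\Bst}{B_{\mathrm{st}}^+}
\newcommand{\reg}{\mathrm{reg}}
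\newcommand{\per}{\mathrm{per}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Dtr}{\mathrm{Dtr}}
\newcommand{\BK}{\exp_{\mathrm{BK}}}

\begin{document}

\title{The syntomic regulator of polylogarithmic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of Besser and de Jeu: for a complete discretely valued subfield $K$ of $\C_p$ and $n\geq 2$, the syntomic regulator $K_{2n-1}(K)\to K$ is computed on de Jeu's polylogarithmic classes by Coleman's $p$-adic polylogarithm, with no condition on the reduction of the symbols.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, $K\subseteq \C_p$ a complete discretely valued subfield and $n\geq 2$. This paper gives a formula for the syntomic regulator
$$
\reg\colon K_{2n-1}(K)_\Q\cong K_{2n-1}(\cO_K)_\Q\to K
$$
on the classes which are built from polylogarithmic symbols. The formula, conjectured by Besser and de Jeu in 2003, involves the functions
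$$
\LL_n(z):=\sum_{k=0}^{n-1}\frac{(-\log z)^k}{k!}\Li_{n-k}(z),\qquad
\Lmod{n}(z):=\LL_n(z)+\frac{\log z}{n}\LL_{n-1}(z).
$$
Here $\Li_n$ is Coleman's $p$-adic polylogarithm, for a fixed branch of the logarithm with $\log p\in \Q_p$ (see Remark~\ref{rem:branch} for the other branches). We first recall where the conjecture comes from and what was known about it.

\subsection{$K$-theory and polylogarithms}
Zagier \cite{Zag} predicted that the odd $K$-groups of a number field are rationally described by formal sums $\sum_j r_j[x_j]_n$ subject to an inductive condition, and that Borel's regulator is then a sum of values of the complex polylogarithm. The passage from such sums to $K$-theory was constructed by Beilinson--Deligne \cite{BD} and by de Jeu \cite{dJ}. For a field $F$ of characteristic $0$, de Jeu defines $\Q$-vector spaces $\widetilde M_n(F)$, generated by symbols $[x]_n$ for $x\in F\setminus\{0,1\}$, with a differential
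$$
d[x]_2=(1-x)\wedge x,\qquad d[x]_n=[x]_{n-1}\otimes x\quad (n\geq 3).
$$
The kernel of $d$ on $\widetilde M_n(F)$ is denoted by $H^1(\widetilde M_{(n)}(F))$, and there is a map
$$
\widetilde\varphi_n\colon H^1(\widetilde M_{(n)}(F))\to K_{2n-1}^{(n)}(F)
$$
to the weight $n$ part of rational $K$-theory. The construction needs the Beilinson--Soul\'e vanishing for $F$ if $n\geq 3$. It is therefore unconditional for $n=2$, and for number fields.

On the $p$-adic side, Coleman \cite{Col} introduced the functions $\Li_n$ and related their values at roots of unity to $p$-adic $L$-values. Syntomic regulators of cyclotomic classes were computed by Gros and Kurihara \cite{Gro}, Somekawa \cite{Som} and Bannai \cite{Ban}. Besser and de Jeu \cite[Theorems 1.6, 1.10, 1.12]{BdJ} proved the formula
$$
\reg\Big(\widetilde\varphi_n\Big(\sum_j r_j[x_j]_n\Big)\Big)=\pm(n-1)!\sum_j r_j\Lmod{n}(x_j)
$$
in two cases: for roots of unity, and for cocycles of the analogous complex built from \emph{special units}, which are the $x$ with $|x|=|1-x|=1$. They conjectured that it always holds \cite[Conjecture 1.14]{BdJ}.

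The restriction to special units reflects the use of rigid syntomic cohomology, which requires good reduction, and it is a serious one. There are no special units in $\Q_2$, for instance. For a given class over a number field it typically excludes the primes dividing one of the $x_j$ or $1-x_j$. The formula is what makes the regulator computable in the numerical study of the $p$-adic Beilinson conjecture \cite{BBJR}. In weight two, the same dilogarithm enters the definition of the modules over the Habiro ring in \cite{GSWZ}.

\subsection{Main results}
We prove the conjecture in full.

\begin{theorem}[cf.\ Theorem~\ref{thm:conjecture}]\label{thm:intro}
Let $F\subseteq K$ be a subfield and $n\geq 2$. If $n\geq 3$, assume the Beilinson--Soul\'e vanishing for $F$, so that $\widetilde\varphi_n$ is defined. Then the composition
$$
H^1(\widetilde M_{(n)}(F))\xrightarrow{\widetilde\varphi_n}K_{2n-1}^{(n)}(F)\xrightarrow{\reg}K
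$$
is induced by
$$
[x]_n\mapsto \pm(n-1)!\,\Lmod{n}(x),
$$
with a sign depending only on $n$.
\end{theorem}

The vanishing hypothesis is part of the conjecture, and serves only to define the source of the map. Theorem~\ref{thm:regulator} is a version without it. For number fields we obtain the following.

\begin{corollary}[cf.\ Corollary~\ref{cor:number-fields}]
Let $F$ be a number field. For every $p$ and every embedding $F\to\C_p$, the regulators on $K_3(F)_\Q$ and $K_5(F)_\Q$ are given by $\pm\Lmod{2}$ and $\pm 2\,\Lmod{3}$. In any weight $n\geq 2$, a cocycle which is killed by the single-valued complex polylogarithm at all complex embeddings is killed by $\Lmod{n}$ at all $p$-adic embeddings.
\end{corollary}

Our method comes from the computation by Ansch\"utz and Le Bras \cite{ALB} of the cyclotomic trace in degree $2$. They view the trace as an eigenvector of Frobenius, and write down a candidate for it, the $q$-logarithm of a Teichm\"uller lift. They then compare the two on a universal example, where the Dennis trace detects the difference. We carry out these three steps in weight $n$, with rational period rings in place of prisms.

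First, the regulator of a class is $\theta(b)$, where $b$ is the unique element of $(\Bst)^{\varphi=p^n}$ which trivializes a Galois cocycle representing it. This description extends to a single symbol $[x]_n$, although a single symbol is not a class in $K_{2n-1}$. In weight one the eigenvector is $\log[(1-x)^\flat]$.

Second, we let $x$ vary in a disc or an annulus with coordinate $z$. For an analytic function $f$ we construct an eigenvector from
$$
f\big([z^\flat]\exp(-e)\big),
$$
where $e$ is a formal logarithm of the Teichm\"uller lift $[z^\flat]$. The candidate for $[z]_n$ is obtained from $f=\Li_n$. Since $\log z$ is not required to be analytic, the construction applies near $z=0$. One additional term makes it work near $z=1$.

Third, by induction on $n$ the symbol and the candidate differ by a class with coefficients in $\Q_p(n)$. Its Dennis trace vanishes for reasons of weight, so the class is constant. This constant of integration has no counterpart in \cite{ALB}. The distribution relations show that it is zero.

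\begin{remark}
Several ingredients are classical. The characterization of the \'etale polylogarithm by its weight one part (Lemma~\ref{lem:rigidity}) is due to Beilinson and Deligne, cf.\ \cite{HW}. Fixing constants by distribution relations goes back to Coleman, and is also used in \cite{BdJ}. At points of good reduction, Theorem~\ref{thm:periods} on the \'etale polylogarithm is close to known consequences of the crystalline comparison for fundamental groups \cite{Del,Ols,CU}, and to the Coleman--Ihara formula of \cite{NSW}. Our proof uses no comparison theorem for fundamental groups, and treats all points and all ramification indices.
\end{remark}

\subsection{Plan of the paper}
Section~\ref{sec:dennis} contains the detection statement for the Dennis trace. In Section~\ref{sec:eigen} we define the period of a cocycle and discuss Frobenius eigenspaces in families. Section~\ref{sec:polylog} is the core of the paper: it computes the periods of the \'etale polylogarithm. In Section~\ref{sec:K} we recall de Jeu's symbols and determine their \'etale realization. The main theorem is deduced in Section~\ref{sec:regulator}.

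Throughout, $C:=\C_p$, and $L$ denotes a finite extension of $\Q_p$ in $C$. We write $G_K$, $G_L$ for absolute Galois groups. Cohomology of Galois groups and fundamental groups is continuous. We fix a compatible system $\varepsilon$ of primitive $p$-power roots of unity, set $t:=\log[\varepsilon]$, and identify $\Q_p(n)$ with $\Q_pt^n$. If $u$ is a unit on a connected $\Q_p$-scheme, $u^\flat$ denotes a compatible system of $p$-power roots of $u$ on the universal cover. The Kummer cocycle is given by $\kappa_u(\sigma):=at$ if $\sigma(u^\flat)=\varepsilon^au^\flat$, and $\kappa(u)$ is its class with coefficients in $\Q_p(1)$.

\section{The Dennis trace on discs and annuli}\label{sec:dennis}

A \emph{standard affinoid} over $L$ is a closed disc $\{|z-x_0|\leq r\}$ or a closed annulus $\{r_1\leq |z|\leq r_2\}$, with $x_0\in L$ and radii in $|L^\times|$. We put $y:=z-x_0$ in the first case and $y:=z$ in the second. We write $S\Subset S'$ if $S$ and $S'$ are of the same type, with the same coordinate $y$, and if $r<r'$, resp.\ $r_1'<r_1$ and $r_2<r_2'$.

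Let $G_S$ be the \'etale fundamental group of the ring $\cO(S)$, and $\overline G_S$ the kernel of the surjection $G_S\to G_L$. Set
$$
\Gamma(S):=(\cO(S)\otimes_L\overline L)^\times,\qquad \widehat\Gamma(S):=\varprojlim_j\Gamma(S)/\Gamma(S)^{p^j}.
$$
The rings $\cO(S)\otimes_LL'$, for $L'/L$ finite, are principal ideal domains. Kummer theory therefore gives a $G_L$-equivariant isomorphism
$$
\widehat\Gamma(S)\cong \mathrm{Hom}(\overline G_S,\Z_p(1)).
$$

The Dennis trace of a unit $g$ is, up to sign, $dg/g$. We write it in the basis $dy/y$, that is, we set $\Dtr(g):=yg'/g$. Every $g\in\Gamma(S)$ has the form
\begin{equation}\label{eq:unit}
g=c\,y^a(1+h),\qquad c\in \overline L^\times,\quad a\in\Z,\quad \|h\|_S<1,
\end{equation}
with $a=0$ for a disc. Hence $\|\Dtr(g)\|_S\leq 1$, and $\Dtr$ extends to a $\Z_p$-linear, $G_L$-equivariant map
$$
\Dtr\colon\widehat\Gamma(S)\to \cO(S)\widehat\otimes_LC.
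$$

\begin{lemma}\label{lem:dennis}
Let $S\Subset S'$. If $g\in\widehat\Gamma(S')$ satisfies $\Dtr(g)=0$, then $g$ is trivial in $\widehat\Gamma(S)$.
\end{lemma}

\begin{proof}
Let $g_j\in\Gamma(S')$ represent $g$ modulo $p^j$-th powers, so that $\|\Dtr(g_j)\|_{S'}\leq|p|^j$. Write $g_j$ as in \eqref{eq:unit} and expand $\log(1+h)=\sum_ia_iy^i$ on $S'$. Then
$$
\Dtr(g_j)=a+\sum_{i\neq 0}ia_iy^i.
$$
Thus $p^j$ divides $a$, and $\|ia_iy^i\|_{S'}\leq|p|^j$ for all $i$.

There is $\rho<1$ with $\|y^i\|_S\leq\rho^{|i|}\|y^i\|_{S'}$ for all exponents $i$ that occur. Choose $j_0\geq 0$ such that $\rho^i|i|_p^{-1}\leq|p|^{-j_0}$ for all $i\geq 1$. It does not depend on $j$. The function $\phi:=\sum_{i\neq0}a_iy^i$ then satisfies $\|\phi\|_S\leq|p|^{j-j_0}$.

For $j\geq j_0+2$, it follows that $\exp(\phi)$ is a $p^{j-j_0-2}$-th power in $\Gamma(S)$. The function $(1+h)\exp(-\phi)$ has derivative zero, so it is a constant. Therefore $g_j$ is a $p^{j-j_0-2}$-th power in $\Gamma(S)$. As $j$ is arbitrary, the lemma follows.
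\end{proof}

\begin{proposition}\label{prop:constant}
Let $S\Subset S'$ and $n\geq 2$. The restriction to $S$ of any class in $H^1(G_{S'},\Q_p(n))$ comes from $H^1(G_L,\Q_p(n))$.
\end{proposition}

\begin{proof}
After multiplication by a power of $p$, the class has coefficients in $\Z_p(n)$. Its restriction to $\overline G_{S'}$ is $G_L$-invariant. It thus has the form $g\otimes t^{n-1}$, where $G_L$ acts on $g\in\widehat\Gamma(S')$ through the $(1-n)$-th power of the cyclotomic character. The Laurent coefficients of $\Dtr(g)$ give elements of $C(n-1)^{G_L}$, and this group is zero by Tate's theorem \cite{Tat}. By Lemma~\ref{lem:dennis} the class vanishes on $\overline G_S$. We conclude by inflation-restriction.
\end{proof}

\section{Frobenius eigenspaces}\label{sec:eigen}

We use Fontaine's rings $\Bcr\subseteq\BdR$ for $C$, with the map $\theta\colon\BdR\to C$, whose kernel is generated by $t$. Put
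$$
\ell:=\log([p^\flat]/p)+\log p,\qquad \Bst:=\Bcr[\ell]\subseteq \BdR,\qquad E_n:=(\Bst)^{\varphi=p^n},
$$
where $\varphi(\ell)=p\ell$. We need two facts from \cite{Fon}. The $G_K$-invariants of $\Bst$ form the maximal absolutely unramified subfield of $K$, on which $\varphi$ is an isometry. Hence
\begin{equation}\label{eq:no-invariants}
E_n^{G_K}=0\qquad (n\geq 1).
\end{equation}
Moreover,
\begin{equation}\label{eq:fontaine}
(\Bcr)^{\varphi=p^n}\cap t^n\BdR=\Q_pt^n.
\end{equation}

Let $u\in C^\times$, with a system of roots $u^\flat$. Choose $M\geq 1$ and $a\in\Z$ such that $g:=u^Mp^{-a}$ satisfies $|g-1|<1$. With $g^\flat:=(u^\flat)^M(p^\flat)^{-a}$, set
\begin{equation}\label{eq:log}
\log[u^\flat]:=\frac1M\big(a\ell+\log[g^\flat]\big)\in E_1.
\end{equation}
This element does not depend on $M$ and is additive in $u^\flat$. It satisfies $\theta(\log[u^\flat])=\log u$, and $(\sigma-1)\log[u^\flat]=\kappa_u(\sigma)$ if $u\in K$ and $\sigma\in G_K$.

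\begin{definition}\label{def:period}
Let $n\geq1$, let $W$ be a finite-dimensional $\Q_p$-representation of $G_K$, and let
$$
\mu\colon W\to E_n\cap t\BdR
$$
be linear and equivariant. We say that the class of a cocycle $c$ with values in $W$ \emph{has a period} if there is $b\in E_n$ such that
$$
\mu(c(\sigma))=(\sigma-1)b
$$
for all $\sigma$ in an open subgroup of $G_K$. We then put $\per(c):=\theta(b)$.
\end{definition}

The element $b$ is unique, by \eqref{eq:no-invariants} for finite extensions of $K$. Changing $c$ by a coboundary changes $b$ by an element of $\mu(W)\subseteq\ker\theta$. So $\per$ is a well-defined linear form on a subspace of $H^1(G_K,W)$. It is compatible with finite extensions of $K$ and with morphisms of pairs $(W,\mu)$.

We now pass to families. Let $S$ be a standard affinoid over $L$ and $\overline R\supseteq\overline L$ the universal finite \'etale cover of $\cO(S)$. Let $\Lambda$ be the completion of $\overline R$ for the spectral norm. It is a perfectoid $C$-algebra with an action of $G_S$, cf.\ \cite[\S4]{Sch}. The ring $\BdR(\Lambda)$ is $t$-torsion free and $t$-adically complete, and $\BdR(\Lambda)/t=\Lambda$. Each $\BdR(\Lambda)/t^j$ is a Banach $L$-algebra with a continuous action of $G_S$. A \emph{point} of $\Lambda$ is a continuous homomorphism of $C$-algebras $s\colon\Lambda\to C$. We also write $s$ for the induced map $\BdR(\Lambda)\to\BdR$.

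\begin{lemma}\label{lem:Lambda}
Let $g\in\Lambda$.
\begin{enumerate}
\item We have $\|g\|=\sup_s|s(g)|$, where $s$ runs over the points of $\Lambda$.
\item If $s(g)\in\Q_p$ for all $s$, then $g\in\Q_p$.
\item If $\|g-1\|<1$, then $g$ has a compatible system of $p$-power roots in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\overline R$ is a union of connected reduced affinoid algebras $R'$, and (1) holds for their elements by the maximum principle. It extends to $\Lambda$ by continuity.

For (2), fix $\eta\in p^\Q$ and choose $g'$ in some $R'$ with $\|g-g'\|<\eta$. The values of $g'$ lie in finitely many disjoint closed discs of radius $\eta$ with centres in $\Q_p$. Their preimages form a finite disjoint cover of $\mathrm{Sp}(R')$ by affinoid subdomains, so only one of them is non-empty. Hence $g$ is within $\eta$ of an element of $\Q_p$, for every $\eta$.

For (3), write $g=g_0g_1$ with $g_0\in\overline R^\times$ and $\|g_1-1\|\leq|p|^3$. Both factors have $p$-th roots in $\Lambda$. Any $p$-th root $h$ of $g$ satisfies $\|h-1\|<1$, so the argument can be repeated.
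\end{proof}

Let $U_1\subseteq\BdR(\Lambda)$ be the $\Q_p$-vector space of all $\log[g^\flat]$, with $\|g-1\|<1$ and $g^\flat$ any system of roots of $g$. Let $U_j$ be the span of the products of $j$ elements of $U_1$. These spaces are $G_S$-stable, and every point of $\Lambda$ maps $U_j$ into $(\Bcr)^{\varphi=p^j}$. The next statement is a form of the fundamental exact sequence, cf.\ \cite{Cz}. We include the short proof.

\begin{proposition}\label{prop:fundamental}
For $j\geq 1$ the sequence
$$
0\to\Q_pt^j\to U_j\to\BdR(\Lambda)/t^j\to0
$$
is exact.
\end{proposition}

\begin{proof}
Every sufficiently small element of $\Lambda$ is a logarithm $\log g$ with $\|g-1\|<1$. By Lemma~\ref{lem:Lambda}(3), the map $\theta\colon U_1\to\Lambda$ is therefore onto. Choose $\omega\in U_1$ with $\theta(\omega)=1$. For $0\leq i<j$, the subspace $t^i\omega^{j-1-i}U_1$ of $U_j$ maps onto $t^i\BdR(\Lambda)/t^{i+1}$. This proves surjectivity.

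Let $b=t^jb'\in U_j$, with $b'\in\BdR(\Lambda)$. By \eqref{eq:fontaine}, $s(b')\in\Q_p$ for all points $s$. By Lemma~\ref{lem:Lambda}(2), $a:=\theta(b')$ lies in $\Q_p$, and then $s(b'-a)=0$ for all $s$. Applying Lemma~\ref{lem:Lambda}(1) to the graded pieces of the $t$-adic filtration gives $b'=a$.
\end{proof}

The same sequence is exact with $C$ in place of $\Lambda$. Its connecting map, restricted to $K\subseteq(\BdR/t^n)^{G_K}$, is the Bloch--Kato exponential
$$
\BK\colon K\to H^1(G_K,\Q_p(n)).
$$
It is bijective if $n\geq2$ and $K$ is finite over $\Q_p$ \cite[Example 3.9]{BK}. For $W=\Q_pt^n$, with $\mu$ the inclusion, the definitions give
\begin{equation}\label{eq:per-exp}
\per(\BK(a))=a\qquad(a\in K).
\end{equation}

\section{The $p$-adic polylogarithm}\label{sec:polylog}

Put $D:=z\frac{d}{dz}$. By a \emph{cell} we mean either the punctured disc $\{0<|z|<1\}$, or a disc
$$
\{|z-x_0|<|1-x_0|\},\qquad x_0\in\overline\Q_p,\quad |x_0|=1,\quad x_0\neq1.
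$$
The cells partition $\{x\in C: |x|\leq1,\ x\neq0,1\}$, and each of them is an increasing union of standard affinoids. We use the following properties of Coleman's functions \cite[\S\S VI, VII]{Col}, see also \cite[\S2]{BdJ}.
\begin{enumerate}
\item[(C1)] We have $\Li_1(z)=-\log(1-z)$ and $D\Li_n=\Li_{n-1}$. For $|z|<1$, $\Li_n(z)=\sum_{k\geq1}z^k/k^n$. Moreover, $\Li_n$ is rigid analytic on every cell.\footnote{On the residue disc of $1$, it is a polynomial in $\log(1-z)$ with rigid analytic coefficients, and $\log(1-z)$ is rigid analytic on each cell.}
\item[(C2)] If $m\geq 1$ and $z^m\neq1$, then $\Li_n(z^m)=m^{n-1}\sum_{\zeta^m=1}\Li_n(\zeta z)$.
\item[(C3)] We have $\Li_n(z)+(-1)^n\Li_n(1/z)=-(\log z)^n/n!$.
\end{enumerate}
Substituting (C2) and (C3) in the definition of $\LL_n$ gives
\begin{align}
\LL_n(x^m)&=m^{n-1}\sum_{\zeta^m=1}\LL_n(\zeta x),\label{eq:dist}\\
\LL_n(x)+(-1)^n\LL_n(1/x)&=\frac{(-\log x)^n}{n!}.\label{eq:inv}
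\end{align}

We turn to the \'etale side. Let $e$ be a variable, on which $\pi_1(\mathbb{G}_{m,\Q_p})$ acts by
$$
\sigma(e)=e+\kappa_z(\sigma).
$$
For $n\geq1$ consider the representation
$$
P_n:=\bigoplus_{j=1}^n\Q_p\,t^je^{n-j}.
$$
The operator $N:=-\partial/\partial e$ commutes with the action. For $n\geq 2$ it gives an exact sequence
\begin{equation}\label{eq:Pn}
0\to\Q_pt^n\to P_n\xrightarrow{N}P_{n-1}\to0.
\end{equation}
At a point $x\in K^\times$, the substitution $e\mapsto\log[x^\flat]$ defines a $G_K$-equivariant map $\mu_x\colon P_n\to E_n\cap t\BdR$. Periods of classes in $H^1(G_K,P_n)$ will always be taken with respect to $\mu_x$.

\begin{definition}
Let $Y\subseteq\mathbb{G}_{m,L}$ be a non-empty open subscheme. A \emph{system} on $Y$ is a sequence of classes $c_n\in H^1(\pi_1(Y),P_n)$, $n\geq1$, such that $Nc_{n+1}=c_n$. A system on $\mathbb{G}_{m,\Q_p}\setminus\{1\}$ is \emph{polylogarithmic} if $c_1=-\kappa(1-z)$.
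\end{definition}

\begin{lemma}\label{lem:rigidity}
A system is determined by its first term.
\end{lemma}

\begin{proof}
Assume $c_1=0$. Then $c_{n+1}$ comes from a class $c'$ with coefficients in $\ker(N^n)=tP_n$. This representation is a successive extension of the $\Q_p(j)$ with $2\leq j\leq n+1$. Let $\overline\pi$ be the geometric fundamental group of $Y$. An open subgroup of $G_L$ acts on $H^1(\overline\pi,\Q_p(j))$ through the $(j-1)$-th power of the cyclotomic character. Hence $H^1(\overline\pi,tP_n)$ has no $G_L$-invariants, and $c'$ comes from $H^1(G_L,(tP_n)^{\overline\pi})$. As $\kappa_z$ is non-zero on $\overline\pi$, we have $(tP_n)^{\overline\pi}=\Q_pt^{n+1}$. This line is killed by $N$, so $c_n=Nc_{n+1}=0$.
\end{proof}

In particular there is at most one polylogarithmic system. It exists, as we will see again in Proposition~\ref{prop:realization}, and we denote it by $(c_n)$. For $x\in K\setminus\{0,1\}$ we write $c_n(x)$ for the pullback of $c_n$ along $x$, and
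$$
\rho_n(x):=\per(c_n(x))
$$
when the period exists.

\begin{lemma}\label{lem:relations}
The functions $\rho_n$ satisfy the relations \eqref{eq:dist} and \eqref{eq:inv}. More precisely, if all but one of the periods occurring in one of these relations exist, then so does the last one, and the relation holds.
\end{lemma}

\begin{proof}
Let $m\neq0$ be an integer, $\zeta\in L$ a root of unity, and $\psi(z):=\zeta z^m$. Take $\zeta^\flat(z^\flat)^m$ as the system of roots of $\psi(z)$. Since $\log[\zeta^\flat]\in\Q_pt$, the substitution $e\mapsto me+\log[\zeta^\flat]$ defines an equivariant isomorphism
$$
\phi\colon\psi^*P_n\to P_n,\qquad N\phi=m\,\phi N,\qquad \mu_x\circ\phi=\mu_{\psi(x)}.
$$
Therefore $c^{\zeta,m}_n:=m^{1-n}\phi(\psi^*c_n)$ is a system with first term $-\kappa(1-\zeta z^m)$. Its period at $x$ is $m^{1-n}\rho_n(\zeta x^m)$, if either of the two exists.

For $m\geq1$ we have $1-z^m=\prod_{\zeta^m=1}(1-\zeta z)$. By Lemma~\ref{lem:rigidity}, $c_n^{1,m}=\sum_{\zeta^m=1}c_n^{\zeta,1}$, which gives the first relation.

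The cocycles $k_n(\sigma):=(\sigma-1)(-e)^n/n!$ take values in $P_n$ and define a system with first term $-\kappa(z)$. The period of $k_n$ at $x$ is $(-\log x)^n/n!$. As $\kappa(1-1/z)=\kappa(1-z)-\kappa(z)$, Lemma~\ref{lem:rigidity} gives $c_n^{1,-1}=c_n-k_n$. This is the second relation.
\end{proof}

We now construct classes with known periods. Fix a cell $\cD$ and a standard affinoid $S\subseteq\cD$ over $L$, and let $\Lambda$ and $U_j$ be as in Section~\ref{sec:eigen}. The group $G_S$ acts on the polynomial ring $\BdR(\Lambda)[e]$, and this action preserves
$$
\cB_n:=\bigoplus_{j=1}^nU_j\,e^{n-j}
$$
and the ideal $(t,e)^n$. Put
$$
\cQ_n:=\BdR(\Lambda)[e]/(t,e)^n=\bigoplus_{j=1}^n\big(\BdR(\Lambda)/t^j\big)e^{n-j}.
$$
Proposition~\ref{prop:fundamental}, applied to each coefficient, gives a $G_S$-equivariant exact sequence
\begin{equation}\label{eq:family}
0\to P_n\to\cB_n\to\cQ_n\to0.
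\end{equation}
The operator $N$ maps it to the corresponding sequence for $n-1$.

Since $\sigma[z^\flat]=[z^\flat]\exp(\kappa_z(\sigma))$, the unit
$$
\tilde z:=[z^\flat]\exp(-e)\in\cQ_n
$$
is $G_S$-invariant. It lifts $z\in\Lambda$. Let $f$ be a rigid analytic function on $\cD$, given by a series in $y$ with coefficients in $L$. The Banach algebra $\cQ_n$ is a nilpotent thickening of $\Lambda$, so spectral radii in $\cQ_n$ can be computed in $\Lambda$. As $f$ converges beyond $S$, we may substitute $\tilde z$ for $z$ in its series. We obtain an invariant element $f(\tilde z)\in\cQ_n$.

The map $N\colon\cQ_n\to\cQ_{n-1}$ is a continuous derivation with $N\tilde z=\tilde z$. Hence $N(f(\tilde z))=(Df)(\tilde z)$. Applying powers of $N$ and setting $e=0$, we find
\begin{equation}\label{eq:taylor}
f(\tilde z)\equiv\sum_{k=0}^{n-1}(D^kf)(z)\frac{(-e)^k}{k!}\pmod t.
\end{equation}

Near $z=1$ one more term is needed, because $1-z$ is not a unit of the valuation ring. Let $v\in\Q$ be the valuation of $1-z$, normalized by $v(p)=1$. It is constant on $\cD$. Formula \eqref{eq:log} makes sense for $u=1-z$ on $S$, and gives
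$$
\log[(1-z)^\flat]\in v\ell+U_1.
$$
If $v=0$, put $w_n:=0$. If $v\neq0$, then $\cD$ lies in the residue disc of $1$. In this case $\log[z^\flat]\in U_1$ is defined, and $\log[z^\flat]-e$ is $G_S$-invariant. We put
$$
w_n:=-v\ell\,\frac{(\log[z^\flat]-e)^{n-1}}{(n-1)!}.
$$
In both cases $w_1=-v\ell$, $Nw_n=w_{n-1}$ for $n\geq2$, and $(\sigma-1)w_n\in\cB_n$. The last property holds because $(\sigma-1)\ell\in\Q_pt$.

\begin{definition}
By \eqref{eq:family} there is an element $b_f\in w_n+\cB_n$, unique up to $P_n$, whose image in $\cQ_n$ is $f(\tilde z)$. For $\sigma\in G_S$, the element $(\sigma-1)b_f$ lies in $\cB_n$ and maps to zero in $\cQ_n$, so it lies in $P_n$. We denote the class of this cocycle by
$$
\partial_n(f)\in H^1(G_S,P_n).
$$
\end{definition}

The cocycle is continuous, since $P_n$ embeds in the Banach space $\cQ_{n+1}$, on which $G_S$ acts continuously. The construction is compatible with shrinking $S$ and with enlarging $L$.

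\begin{proposition}\label{prop:local}
The classes $\partial_n(f)$ have the following properties.
\begin{enumerate}
\item $\partial_1(\Li_1)=-\kappa(1-z)$.
\item $N\partial_n(f)=\partial_{n-1}(Df)$ for $n\geq2$.
\item For $a\in L$, the difference $\partial_n(f+a)-\partial_n(f)$ is the image of $\BK(a)$ under $H^1(G_L,\Q_pt^n)\to H^1(G_S,P_n)$.
\item If $K\supseteq L$ and $x\in S(K)$, the pullback of $\partial_n(f)$ along $x$ has the period
$$
\sum_{k=0}^{n-1}(D^kf)(x)\frac{(-\log x)^k}{k!}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), take $b_f=-\log[(1-z)^\flat]$. For (2), note that $Nb_f$ is a possible choice of $b_{Df}$. For (3), add to $b_f$ a lift of $a\in\BdR/t^n$ to the space $U_n$ formed for $C$.

For (4), choose a point $s$ of $\Lambda$ above $x$. It determines a homomorphism $G_K\to G_S$ for which $s$ is equivariant, and a system of roots $x^\flat:=s(z^\flat)$. Extend $s$ to an equivariant ring homomorphism
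$$
\BdR(\Lambda)[e]\to\BdR,\qquad e\mapsto\log[x^\flat].
$$
It restricts to $\mu_x$ on $P_n$ and maps $w_n+\cB_n$ into $E_n$. The image $b$ of $b_f$ is therefore the eigenvector of Definition~\ref{def:period}. As $b_f$ has degree less than $n$ in $e$, its reduction modulo $t$ is exactly the polynomial on the right of \eqref{eq:taylor}. Evaluating this polynomial at $z=x$ and $e=\log x$ gives $\theta(b)$.
\end{proof}

\begin{theorem}\label{thm:periods}
For every $n\geq1$ and every $x\in K\setminus\{0,1\}$, the class $c_n(x)$ has a period, and
$$
\rho_n(x)=\LL_n(x).
$$
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:relations} and \eqref{eq:inv}, we may assume $|x|\leq1$. By Proposition~\ref{prop:local}(4) it then suffices to prove the following assertion.
\begin{quote}
$(A_n)$ Let $S$ be a standard affinoid in a cell $\cD$. For $L$ large enough, the series of $\Li_n$ on $\cD$ has coefficients in $L$, and $c_n|_S=\partial_n(\Li_n)$.
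\end{quote}
The assertion $(A_1)$ is Proposition~\ref{prop:local}(1). Let $n\geq2$ and assume $(A_{n-1})$.

Choose $S\Subset S'\subseteq\cD$, and take $L$ so large that $(A_{n-1})$ applies to $S'$. Let $f$ be obtained from the series of $\Li_n$ on $\cD$ by deleting its constant term. Then $Df=\Li_{n-1}$, and $f$ has coefficients in $L$. By Proposition~\ref{prop:local}(2), the class $c_n|_{S'}-\partial_n(f)$ is killed by $N$. By \eqref{eq:Pn} it comes from $H^1(G_{S'},\Q_pt^n)$.

By Proposition~\ref{prop:constant} and the surjectivity of $\BK$ for $L$, the restriction of this class to $S$ is the image of $\BK(a')$ for some $a'\in L$. Proposition~\ref{prop:local}(3) gives
$$
c_n|_S=\partial_n(f+a').
$$
Write $f+a'=\Li_n+a$ with $a\in C$. By Proposition~\ref{prop:local}(4), $\rho_n(x)$ exists at all algebraic points $x$ of $S$, and
$$
\delta(x):=\rho_n(x)-\LL_n(x)=a.
$$
As $\cD$ is an increasing union of such $S$, the function $\delta$ is constant on the algebraic points of each cell. To prove $(A_n)$, it remains to see that $\delta=0$.

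By Lemma~\ref{lem:relations} and \eqref{eq:dist}, we have
\begin{equation}\label{eq:delta}
\delta(x^m)=m^{n-1}\sum_{\zeta^m=1}\delta(\zeta x)
\end{equation}
whenever $0<|x|\leq1$ and $x^m\neq1$. We distinguish three cases.

If $|x|<1$, all points in \eqref{eq:delta} lie in the same cell. Thus $\delta(x)=m^n\delta(x)$ for all $m$, and $\delta(x)=0$.

If $|x|=|1-x|=1$, the cell of $x$ is its residue disc, which contains $\zeta x$ for all $\zeta$ with $\zeta^p=1$. Taking $m=p$ gives $\delta(x^p)=p^n\delta(x)$. For some $r\geq1$ the point $x^{p^r}$ lies in the residue disc of $x$. Then $\delta(x)=p^{nr}\delta(x)$, and $\delta(x)=0$.

Finally, let $0<|1-x|<1$ and take $m=p+1$. For $\zeta^m=1$ and $\zeta\neq1$, the point $\zeta x$ falls under the previous case. Moreover,
$$
|x^m-x|=|x-1|\cdot|1+x+\dots+x^{p-1}|<|x-1|,
$$
so $x^m$ lies in the cell of $x$. Hence $\delta(x)=m^{n-1}\delta(x)$. Since $n\geq2$, we get $\delta(x)=0$.
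\end{proof}

\section{Relative $K$-theory and \'etale cohomology}\label{sec:K}

We recall what we need from de Jeu's construction \cite[\S3]{dJ}, which is also reviewed in \cite[\S3]{BdJ}. Let $Y$ be the spectrum of a field of characteristic $0$, or $\Gm\setminus\{1\}$ over such a field. Let $\Sigma$ be a finite set of units on $Y$ such that all $1-u$ and $u-u'$, for distinct $u,u'\in\Sigma$, are units. With $\tau$ the coordinate on $\mathbb{P}^1$, put
$$
X_\Sigma:=\mathbb{P}^1_Y\setminus\big(\{\tau=1\}\cup\{\tau=u:u\in\Sigma\}\big),\qquad\square:=\{\tau=0,\infty\},
$$
and let
$$
\cK_n(Y,\Sigma):=K_n^{(n)}(X_\Sigma^{n-1};\square^{n-1}).
$$
This is the weight $n$ part of the rational $K$-theory of the fibre power $X_\Sigma^{n-1}$ over $Y$, relative to the faces $\tau_i=0,\infty$. We have
$$
\cK_1(Y,\Sigma)=\cO(Y)^\times\otimes\Q,\qquad\cK_n(Y,\emptyset)\cong K_{2n-1}^{(n)}(Y).
$$
For $1\leq i\leq n-1$ there are boundary maps $\cK_n(Y,\Sigma)\to\cK_{n-1}(Y,\Sigma)$ at the divisors $\tau_i=u$, and products
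$$
K_1^{(1)}(X_\Sigma;\square)\otimes\cK_{n-1}(Y,\Sigma)\to\cK_n(Y,\Sigma)
$$
which place the first factor in the $i$-th coordinate. We call a sum of such products \emph{decomposable}. For a field $F$, let $\cK_n(F)$ be the colimit of the $\cK_n(F,\Sigma)$ over $\Sigma$. The construction has the following properties.
\begin{enumerate}
\item[(J1)] Over $Y=\mathbb{G}_{m,\Q}\setminus\{1\}$ there are elements $[z]_n\in\cK_n(Y,\{z\})$ such that $[z]_1=1-z$, and such that the boundary of $[z]_n$ at $\tau_i=z$ is $\pm[z]_{n-1}$ for each $i$. For $x\in F\setminus\{0,1\}$, the symbol $[x]_n\in\cK_n(F)$ is the pullback of $[z]_n$.
\end{enumerate}
For the next two properties, assume that $n=2$, or that $n\geq3$ and $F$ satisfies the Beilinson--Soul\'e vanishing.
\begin{enumerate}
\item[(J2)] There are $\Q$-vector spaces $M_k(F)$, for $1\leq k\leq n$, generated by the $[x]_k$, with $M_1(F)=F^\times\otimes\Q$. For $k\geq2$, a linear combination of symbols which vanishes in $M_k(F)$ is decomposable in $\cK_k(F)$, and $[x]_k\mapsto[x]_{k-1}\otimes x$ defines a map $d\colon M_k(F)\to M_{k-1}(F)\otimes F^\times$. There is a map
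$$
\varphi_n\colon\ker\big(d|_{M_n(F)}\big)\to K_{2n-1}^{(n)}(F)
$$
such that the image of $\varphi_n(\sum_jr_j[x_j]_n)$ in $\cK_n(F)$ is $\sum_jr_j[x_j]_n$ plus a decomposable element.
\item[(J3)] The space $\widetilde M_n(F)$ is the quotient of $M_n(F)$ by the elements $[x]_n+(-1)^n[1/x]_n$. The projection identifies $\ker(d|_{M_n(F)})$ with $H^1(\widetilde M_{(n)}(F))$, and $\widetilde\varphi_n$ is the map induced by $\varphi_n$.
\end{enumerate}

Now let $Y$ be $\mathrm{Spec}(K)$ or $\mathbb{G}_{m,\Q_p}\setminus\{1\}$. We apply the Chern character with values in continuous \'etale cohomology \cite{Jan}. It is induced by a morphism of motivic ring spectra, cf.\ \cite{CD1,CD2}. It therefore extends to multi-relative groups, is multiplicative, and commutes with pullbacks and with the boundary maps at the divisors above, whose normal bundles are trivial.

The geometric fibres of $X_\Sigma\to Y$ are connected affine curves. Their cohomology relative to $\square$ is thus concentrated in degree $1$. With coefficients in $\Q_p(1)$ it forms a local system $V_\Sigma$, which sits in an exact sequence
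$$
0\to\Q_p(1)\to V_\Sigma\xrightarrow{\res}\Q_p^\Sigma\to0.
$$
For $u\in\Sigma$, the function $(\tau-u)/(\tau-1)$ takes the value $1$ at $\infty$ and the value $u$ at $0$. A choice of $u^\flat$ trivializes its Kummer torsor along $\square$. This gives an element $e_u$ in the stalk of $V_\Sigma$, with residue $1$ at $u$ and residue $0$ at the other elements of $\Sigma$. Normalizing the sign of the inclusion of $\Q_p(1)$, we have
$$
V_\Sigma=\Q_pt\oplus\bigoplus_{u\in\Sigma}\Q_pe_u,\qquad\sigma(e_u)=e_u+\kappa_u(\sigma).
$$
By the K\"unneth formula, the Chern character becomes a map
$$
\ch\colon\cK_n(Y,\Sigma)\to H^n\big(X_\Sigma^{n-1},\square^{n-1};\Q_p(n)\big)=H^1\big(\pi_1(Y),V_\Sigma^{\otimes(n-1)}(1)\big).
$$
Up to signs, it has the following properties. For $n=1$ it is the Kummer map. For $\Sigma=\emptyset$ it is the Chern character of $K_{2n-1}(Y)$. Boundary maps correspond to $\res$ on the $i$-th tensor factor. Products correspond to inserting, in the $i$-th place, an element of
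$$
H^1(X_\Sigma,\square;\Q_p(1))=V_\Sigma^{\pi_1(Y)}.
$$

For $Y=\mathbb{G}_{m,\Q_p}\setminus\{1\}$, multiplication of polynomials, with $e_z\mapsto e$, defines an equivariant map $\mathrm{mult}\colon V_{\{z\}}^{\otimes(n-1)}(1)\to P_n$.

\begin{proposition}\label{prop:realization}
There are signs $\eta_n\in\{\pm1\}$ such that the classes
$$
c_n:=\frac{\eta_n}{(n-1)!}\,\mathrm{mult}(\ch[z]_n)
$$
form a polylogarithmic system.
\end{proposition}

\begin{proof}
Let $\res_i$ be the residue on the $i$-th factor. By (J1), there are signs $\epsilon_{n,i}$ with
$$
\res_i(\ch[z]_n)=\epsilon_{n,i}\,\ch[z]_{n-1}.
$$
Apply the residue on all remaining factors. The left side then no longer depends on $i$, while $\ch[z]_{n-1}$ is mapped to $\pm\kappa(1-z)\neq0$. Hence $\epsilon_{n,i}=\epsilon_n$ is independent of $i$. By the Leibniz rule, $N\circ\mathrm{mult}=-\mathrm{mult}\circ\sum_i\res_i$. Therefore
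$$
N\,\mathrm{mult}(\ch[z]_n)=-(n-1)\,\epsilon_n\,\mathrm{mult}(\ch[z]_{n-1}).
$$
Choose $\eta_1$ such that $c_1=-\kappa(1-z)$, and put $\eta_n:=-\epsilon_n\eta_{n-1}$.
\end{proof}

It remains to relate $\ch$ to the syntomic regulator of \cite{Bes}, whose target $H^1_{\mathrm{syn}}(\cO_K,n)$ is identified with $K$ as in \cite{BdJ}. For $K$ finite over $\Q_p$ one has
\begin{equation}\label{eq:syn-et}
\ch=\pm\BK\circ\reg\colon K_{2n-1}(\cO_K)\to H^1(G_K,\Q_p(n)),
\end{equation}
with a sign fixed by the conventions, by \cite[\S9]{Bes} and \cite{Niz}.

\begin{lemma}\label{lem:syn-et}
Formula \eqref{eq:syn-et} holds for every complete discretely valued subfield $K\subseteq C$ and every $n\geq 2$.
\end{lemma}

\begin{proof}
By the Ax--Sen--Tate theorem, $K\cap\overline\Q_p$ is dense in $K$. Choose a finite extension $L\subseteq K$ of $\Q_p$ containing a uniformizer of $K$. By N\'eron desingularization, $\cO_K$ is a filtered colimit of smooth $\cO_L$-algebras. A given class in $K_{2n-1}(\cO_K)$ is thus of the form $\iota_*\alpha$, where $\iota\colon A\to\cO_K$ is a map from a smooth $\cO_L$-domain and $\alpha\in K_{2n-1}(A)$. By Hensel's lemma there is a map $\iota'\colon A\to\cO_{L'}\subseteq\cO_K$, with $L'/L$ finite, which is congruent to $\iota$ modulo the maximal ideal. Formula \eqref{eq:syn-et} holds for $\iota'_*\alpha$. It suffices to see that neither side distinguishes $\iota_*\alpha$ from $\iota'_*\alpha$.

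As $n\geq2$, the group $H^1_{\mathrm{syn}}(A,n)$ is the rigid cohomology in degree $0$ of the special fibre. The maps $\iota$ and $\iota'$ agree on it.

The first geometric cohomology group of the smooth variety $\mathrm{Spec}(A[1/p])$ has no Galois invariants after a twist by $n\geq2$, because of its Hodge--Tate weights. Hence $\ch(\alpha)$ comes from the field of constants of $A[1/p]$. This field is unramified over $L$, since $A$ is smooth with non-empty special fibre. So $\iota$ and $\iota'$ agree on it as well.
\end{proof}

\section{The syntomic regulator in degree $2n-1$}\label{sec:regulator}

Let $\Sigma\subseteq K\setminus\{0,1\}$ be finite. The rules $t\mapsto t$ and $e_u\mapsto\log[u^\flat]$ define an equivariant map $\mu\colon V_\Sigma\to E_1$. Taking products, we get
$$
\mu^{(n)}\colon V_\Sigma^{\otimes(n-1)}(1)\to E_n\cap t\BdR,\qquad v_1\otimes\dots\otimes v_{n-1}\otimes t\mapsto t\prod_i\mu(v_i).
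$$
These maps are compatible with enlarging $\Sigma$. We can therefore speak of the period of an element $\beta\in\cK_n(K)$, meaning $\per(\ch\,\beta)$ with respect to $\mu^{(n)}$.

\begin{proposition}\label{prop:three}
Let $n\geq2$.
\begin{enumerate}
\item The image in $\cK_n(K)$ of $\alpha\in K_{2n-1}^{(n)}(K)$ has period $\pm\reg(\alpha)$.
\item A decomposable element has period $0$.
\item The symbol $[x]_n$ has period $\eta_n(n-1)!\,\LL_n(x)$.
\end{enumerate}
The sign in (1) depends only on $n$.
\end{proposition}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:syn-et} and \eqref{eq:per-exp}. For (2), note that $\mu$ vanishes on $V_\Sigma^{G_K}$ by \eqref{eq:no-invariants}. The class of a product is represented by a cocycle with one tensor factor in $V_\Sigma^{G_K}$, and $\mu^{(n)}$ kills this cocycle. For (3), take $\Sigma=\{x\}$. Then $\mu^{(n)}=\mu_x\circ\mathrm{mult}$, so the claim follows from Proposition~\ref{prop:realization} and Theorem~\ref{thm:periods}.
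\end{proof}

Since the period is linear, we obtain a formula which requires no vanishing conjecture.

\begin{theorem}\label{thm:regulator}
Let $n\geq2$ and $\alpha\in K_{2n-1}^{(n)}(K)$. Assume that the image of $\alpha$ in $\cK_n(K)$ is the sum of $\sum_jr_j[x_j]_n$ and a decomposable element, with $r_j\in\Q$ and $x_j\in K\setminus\{0,1\}$. Then
$$
\reg(\alpha)=\pm(n-1)!\sum_jr_j\LL_n(x_j),
$$
with a sign depending only on $n$. \qed
\end{theorem}

Besser and de Jeu allow several choices for the function $\Lmod{n}$. The following statement covers all of them.

\begin{theorem}\label{thm:conjecture}
Let $F\subseteq K$ be a subfield and $n\geq2$. If $n\geq 3$, assume the Beilinson--Soul\'e vanishing for $F$. Let
$$
\mathcal{L}(z)=\sum_{k=0}^{n-1}a_k(\log z)^k\Li_{n-k}(z),\qquad a_k\in\Q,\quad a_0=1,
$$
satisfy $\mathcal{L}(z)+(-1)^n\mathcal{L}(1/z)=0$, as $\Lmod{n}$ does. Then $[x]_n\mapsto\mathcal{L}(x)$ defines a linear form on $\widetilde M_n(F)$, and
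$$
\reg\circ\widetilde\varphi_n=\pm(n-1)!\,\mathcal{L}\qquad\text{on }H^1(\widetilde M_{(n)}(F)).
$$
\end{theorem}

\begin{proof}
The inversion formula for $\Lmod{n}$ follows from \eqref{eq:inv} in weights $n$ and $n-1$.

For $1\leq k\leq n$, the rule $[x]_k\mapsto\LL_k(x)$ defines a linear form on $M_k(F)$. For $k=1$ it is $-\log$. For $k\geq2$ this follows from (J2) and Proposition~\ref{prop:three}(2),(3). If $k<n$, we compose the $(n-k)$-fold iterate of $d$ with $\LL_k\otimes\log^{\otimes(n-k)}$. This shows that
$$
[x]_n\mapsto\LL_k(x)(\log x)^{n-k}
$$
defines a linear form on $M_n(F)$ which vanishes on $\ker d$.

As $a_0=1$, the function $\mathcal{L}-\LL_n$ is a linear combination of the functions $\LL_k\cdot\log^{n-k}$ with $1\leq k<n$. Hence $\mathcal{L}$ defines a linear form on $M_n(F)$ which agrees with $\LL_n$ on $\ker d$. By its inversion formula, it factors through $\widetilde M_n(F)$. By (J2) and Theorem~\ref{thm:regulator}, we have $\reg\circ\varphi_n=\pm(n-1)!\,\LL_n$ on $\ker d$. We conclude by (J3).
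\end{proof}

\begin{corollary}\label{cor:number-fields}
Let $F$ be a number field and $\sigma\colon F\to\C_p$ an embedding.
\begin{enumerate}
\item For $n=2,3$, every $\alpha\in K_{2n-1}(F)_\Q$ has the form $\widetilde\varphi_n(\sum_jr_j[x_j]_n)$, and then
$$
\reg(\sigma_*\alpha)=\pm(n-1)!\sum_jr_j\Lmod{n}(\sigma x_j).
$$
\item Let $n\geq2$ and $\xi=\sum_jr_j[x_j]_n\in H^1(\widetilde M_{(n)}(F))$. If Zagier's single-valued polylogarithm of weight $n$ vanishes on $\xi$ at all embeddings $F\to\C$, then $\sum_jr_j\Lmod{n}(\sigma x_j)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Number fields satisfy the Beilinson--Soul\'e vanishing, and $\sigma(F)$ lies in a finite extension of $\Q_p$. So Theorem~\ref{thm:conjecture} applies. By \cite{dJ}, the composition of $\widetilde\varphi_n$ with the complex regulators is a non-zero multiple of the single-valued polylogarithm. For $n=2,3$ the map $\widetilde\varphi_n$ is bijective, by the work of Suslin \cite{Sus} and Goncharov \cite{Gon}, cf.\ \cite[\S5]{dJ}. This gives (1). In (2), Borel's theorem implies $\widetilde\varphi_n(\xi)=0$, and we apply Theorem~\ref{thm:conjecture}.
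\end{proof}

\begin{remark}\label{rem:branch}
The values $\Li_k(x)$ depend polynomially on the choice of $\log p$, cf.\ \cite[\S2]{BdJ}. The identities of Theorems~\ref{thm:regulator} and~\ref{thm:conjecture} hold for all choices $\log p\in\Q_p$, and the regulator does not depend on this choice. They therefore hold for every branch of the logarithm on $\C_p^\times$.
\end{remark}

\end{document}
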